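\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Mon}{\mathrm V}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Realization of separative monoids]{A realization theorem for separative refinement monoids}
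\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A commutative monoid is {\em separative} if $2a=a+b=2b$ implies $a=b$. For a ring $R$, let $\Mon(R)$ be the monoid of isomorphism classes of finitely generated projective $R$-modules. We prove that every countable separative conical refinement monoid is isomorphic to $\Mon(R)$ for a von Neumann regular ring $R$. Moreover, $R$ can be taken to be an algebra over any given countable field. This solves the realization problem for regular rings in the separative case.
\end{abstract}
\maketitle

\section{Introduction}

Let $R$ be a ring. Recall that $R$ is {\em (von Neumann) regular} if $x\in xRx$ for all $x\in R$. The monoid $\Mon(R)$ of equivalence classes of idempotent matrices over a regular ring is conical and has the refinement property \cite[Theorem 2.8]{Goo}.

In \cite{Goo95}, Goodearl asked which monoids arise in this way. Wehrung \cite{Weh} found a conical refinement monoid of size $\aleph_2$ that does not. The {\em realization problem} asks whether all countable ones do; see \cite{Ara}. The answer is known to be positive for dimension monoids \cite{Ell,EHS}, for groups with a new zero adjoined \cite{AGP}, for graph monoids \cite{AB}, for finitely generated monoids \cite{ABP} and, most recently, for super adaptable monoids \cite{ABCPV}. All these are {\em tame}, that is, direct limits of finitely generated refinement monoids. Tame monoids are separative and unperforated \cite{AG15}. Some particular monoids that are not tame have been realized as well \cite{CL,AG17}.

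In this paper, we show that separativity alone suffices: every countable separative conical refinement monoid is $\Mon(R)$ for a regular algebra $R$ over any prescribed countable field (Theorem \ref{thm:main}). Thus we obtain a complete description of the monoids of countable separative regular rings. The field cannot be arbitrary, since some countable separative monoids are not realizable over an uncountable field \cite[Section 4]{Ara}, \cite{AG17}. We do not settle the problem for non-separative monoids.

The ring is obtained from a direct limit of categories whose objects carry values in the monoid. Isomorphisms are adjoined by Bergman's construction \cite{Ber}. To make a morphism regular, we have to give a value to its cokernel. This leads to systems of linear inequalities, which we solve up to a bounded error in Section 3, in the spirit of the proximity theorems of integer programming \cite{CGST}. In Section 4 we show that these systems impose no new condition on the old values. The use of finite truncations of infinite-dimensional representations to build regular rings goes back to \cite{CL}. Lemma \ref{lemma:rigid} is a relative of the rank rigidity theorems of \cite{DKMV,SV}, and its proof ends with an argument from \cite{Bon}.

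\section{Definitions and basic facts}

A commutative monoid is {\em conical} if $a+b=0$ implies $a=b=0$. It is a {\em refinement monoid} if, whenever $a_1+a_2=b_1+b_2$, there are $c_{ij}$ with $a_i=c_{i1}+c_{i2}$ and $b_j=c_{1j}+c_{2j}$. We write $a\leq b$ if $a+c=b$ for some $c$. An {\em ideal} is a submonoid that is a lower set, and $\gen f$ is the ideal generated by $f$. Separativity is equivalent to the following: if $a+c=b+c$ and $c\in\gen a\cap\gen b$, then $a=b$ \cite[Lemma 2.1]{AGOP}.

\medskip
\noindent{\bf Notation.} Throughout, $M$ is a separative conical refinement monoid, $K$ is a countable algebraically closed field and $0\in\N$. We write $G(f)$ for the Grothendieck group of $\gen f$, preordered by the image of $\gen f$. If $f\in\gen{f'}$, we suppress the natural map $G(f)\to G(f')$. It need not be injective, so we say in which group a relation holds. An element of $G(f)$ is {\em full} if it is the class of a generator of $\gen f$. Every element $\geq f$ is full.
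\medskip

We use the following standard facts; see \cite{AGOP} and \cite[Chapter 3]{WehDim}.
\begin{enumerate}
\item[(M1)] Finitely many decompositions of an element have a common refinement. If $a\leq nf$, then $f=\sum_{k=0}^nf_k$ and $a=\sum kf_k$ for some $f_k$. Hence $a=2d+r$ with $r\leq f$, and $\gen a$ has a generator below both $a$ and $f$.
\item[(M2)] The lattice of ideals is distributive. The elements of an ideal that lie below a given element form an upward directed set. The quotient of $M$ by an ideal is a separative conical refinement monoid.
\item[(M3)] Two generators of $\gen f$ with the same class in $G(f)$ are equal. Hence, for $a,b\in\gen f$, if $a\leq b$ in $G(f)$, then $a\leq b+f$ in $M$.
\end{enumerate}

\begin{lemma}\label{lemma:descent}
Let $\xi\in G(h)$ vanish in $G(h+e_1+\dots+e_k)$, and let $N_1,\dots,N_k\in\N$. There are $a_i,b_i,d_i\in M$ such that
$$
e_i=d_i+N_i(a_i+b_i),\qquad a_i,b_i\in\gen{d_i}=\gen{e_i},\qquad d_i+a_i=d_i+b_i,
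$$
and $\xi=\sum(a_i-b_i)$ in $G(h+\sum(a_i+b_i))$.
\end{lemma}
\begin{proof}
By (M3), $\xi=x-y$ with $x+\sum e_i=y+\sum e_i$. We remove the $e_i$ from this equation one at a time. So let $x+e=y+e$ and $N\in\N$. Refinement gives $x=z+a'$, $y=z+b'$ and $e=a'+e'=b'+e'$. Repeat this with the last equation, $2N+2$ times in all, and let $a+e''=b+e''$ be the final equation. Then $x+b=y+a$. Each step splits off from $e$ an element above $a$ or, as we please, an element above $b$. So $e=d+N(a+b)$ with $d\geq e''+a+b$, and $d$ is as required.
\end{proof}

\begin{lemma}\label{lemma:interp}
Let $l_i\leq u_j$ in $G(f)$ for $1\leq i\leq 2^\lambda$ and $1\leq j\leq n$. There is $z\in G(f)$ with $l_i\leq z\leq u_j+\lambda f$ for all $i,j$.
\end{lemma}
\begin{proof}
By induction, it suffices to treat $\lambda=1$. Start with any $z=l_1+a_1=l_2+a_2$, where $a_i\in\gen f$. For a given $j$, let $b_i$ be the generator of $\gen f$ with class $u_j+f-l_i$. By (M3), $a_1+b_2=a_2+b_1$. Refinement gives $a_i=d+a_i'$ with $a_i'\leq b_i$, so $l_i\leq z-d\leq u_j+f$. Replace $z$ by $z-d$ and pass to the next $j$.
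\end{proof}

We also need two facts about free abelian groups of finite rank \cite[Chapter 2]{BG}. The lattice points of a rational polyhedral cone form a finitely generated monoid (Gordan's lemma). If a finitely generated submonoid generates the group, then it contains all lattice points of some translate of its real cone (the conductor lemma).

By a {\em category} we mean an additive $K$-linear category whose objects are the finite direct sums of finitely many basic objects. Functors are $K$-linear, and $\Vect$ is the category of finite-dimensional vector spaces. We view a category as a category of projective modules over the endomorphism algebra of the sum of its basic objects, and we form cokernels among modules. A functor induces a base change of modules, which preserves cokernels. A morphism $\alpha$ is {\em resolved} if its cokernel is isomorphic to an object. Equivalently, $\alpha\beta\alpha=\alpha$ for some $\beta$ and the idempotent $1-\alpha\beta$ splits in the category. Functors preserve this property.

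\begin{definition}
A {\em frame} is an object $B$ with split epimorphisms $g_j:B\to B_j$, $j=0,\dots,m$. A {\em solution} of the frame is a morphism $i:S\to B$ such that all $g_ji$ are invertible. We regard $S$ as a subobject of $B$.
\end{definition}

Given finitely many frames $B^r$ in $\cC$, we write $\cC\gen{B^r}$ for the category obtained by universally adjoining, for each frame, a section $i$ of $g_0$ and inverses of the $g_ji$.

For a frame of vector spaces, a solution is a common complement of the kernels $A_j=\ker g_j$. In finite dimension we put $\rho_j(B)=\dim B_j-\dim B_0$, and we call $B$ {\em balanced} if all $\rho_j(B)$ vanish. Since $K$ is infinite, $B$ has a solution iff it is balanced.

Let $S^1\oplus F\subseteq B$ be subspaces such that every $g_j$ is injective on $S^1$ and surjective on $S^1\oplus F$. The maps $F\to B_j/g_jS^1$ form the {\em induced frame} on $F$. If $S$ solves it, then $S^1\oplus S$ solves $B$. The same is true after tensoring with an object of a category and adding a further frame as a direct summand.

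\begin{example}\label{ex:iso}
A solution of the frame $P\oplus Q$, with its two projections, is the graph of an isomorphism $P\to Q$. By \cite[Theorem 5.2]{Ber}, if $P,Q$ are nonzero finitely generated projective modules over a $K$-algebra $H$, then universally adjoining such an isomorphism replaces $\Mon(H)$ by its quotient by the relation $[P]=[Q]$.
\end{example}

\begin{example}
For $j\geq1$, the {\em port} $R_j^+$ is the one-dimensional frame in which only $g_j$ is nonzero. The port $R_j^-$ is the one in which only $g_j$ is zero. We have $\rho_j(R_j^\pm)=\pm1$ and $\rho_l(R_j^\pm)=0$ for $l\neq j$.
\end{example}

A {\em test map} is a morphism $g:X\oplus(U\otimes B)\to Y$ of $\cC$, where $U\otimes B$ abbreviates $\bigoplus_rU^r\otimes B^r$ and the $U^r$ are finite-dimensional spaces. We write $g(S)$ for its restriction to $X\oplus(U\otimes S)$. The next lemma is the usual linearization trick.

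\begin{lemma}\label{lemma:linear}
Every morphism of $\cC\gen{B^r}$ has the same cokernel as $g(S)$ for some test map $g$, where $S$ stands for the adjoined solutions.
\end{lemma}
\begin{proof}
Call $a+b(1_U\otimes i)c$, with $a,b,c$ in $\cC$, a pencil. Consider the morphisms $\delta-\beta\theta^{-1}\gamma$, where $\theta$ is an invertible pencil and $\beta,\gamma,\delta$ are in $\cC$. They include the generators and are closed under sums, products and matrices, so every morphism has this form. Its cokernel is that of the pencil $\left(\begin{smallmatrix}\theta&\gamma\\\beta&\delta\end{smallmatrix}\right)$. For a pencil, take $g(x,y)=(ax+by,\,cx-(1\otimes g_0)y)$.
\end{proof}

\section{From inequalities to decompositions}

It is essential that the constants $\kappa$ in this section do not depend on the elements of $M$ involved.

\begin{lemma}\label{lemma:one}
For all $n_1,\dots,n_m\in\Z$ there is $\kappa\in\N$ with the following property. Let $u_1,\dots,u_m\in G(f)$ satisfy $\sum k_iu_i\geq0$ whenever $k\in\N^m$ and $\sum k_in_i=0$. Then there is $x\in G(f)$ with $n_ix+u_i+\kappa f\geq0$ for all $i$.
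\end{lemma}
\begin{proof}
We may assume that all $n_i\neq0$. Let $L=\prod|n_i|$. By Lemma \ref{lemma:interp}, after adding $mf$ to every $u_i$, there is $z$ with $(L/|n_i|)u_i+\sgn(n_i)z\geq0$ for all $i$. Call $w\in G(f)$ {\em $(j,c)$-good} if
\begin{equation}\label{eq:good}
\textstyle\sum k_iu_i+\ell w+c|\ell|f\geq0\quad\text{whenever }k\in\N^m,\ \ell\in\Z,\ \sum k_in_i=2^j\ell.
\end{equation}
The case $\ell=0$ is our assumption. For $\ell\neq0$, divide $k_i$ by $L/|n_i|$ with remainder. We see that $\sum k_iu_i+\ell'z$ is bounded below by a fixed multiple of $f$, for an integer $\ell'$ within $|\ell|+m$ of $\ell\lfloor2^j/L\rfloor$. Hence $\lfloor2^j/L\rfloor z$ is $(j,c^*)$-good, where $c^*$ does not depend on $j$.

Let $w$ be $(j+1,c)$-good, with $c$ even. We shall halve it. The vectors $k$ with $\sum k_in_i\geq0$ form a finitely generated monoid, and so do those with $\sum k_in_i\leq0$. Reducing the coefficients of the generators modulo $2^j$, we see that it suffices to verify \eqref{eq:good} for $2^{\lambda}$ vectors $k$. Here $\lambda=\lambda_j=O(j+1)$, with a constant depending only on the $n_i$. For each of these vectors with $\ell=2\mu+1$ odd, put
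$$
\textstyle b=\sum k_iu_i+\mu w+\frac c2|\ell|f .
$$
Since $w$ is good, $-b\leq b'+w$ for any two such elements $b,b'$. By Lemma \ref{lemma:interp}, there is $z_1$ such that both $z_1$ and $z_2=w+\lambda f-z_1$ lie above all the $-b$. By the same lemma, there is $z_0$ above all the $-b$ with $z_0\leq z_1+\lambda f$ and $z_0\leq z_2+\lambda f$. Thus $w+3\lambda f-2z_0\geq0$. By (M1), this element is $2d+r$ with $d\geq0$ and $0\leq r\leq f$.

Put $y=z_0+d$. Then $y\geq-b$ for all $b$, and $\pm(2y-w)\leq(3\lambda+1)f$. Writing $\ell y$ as $\mu(2y)+y$ or as $\mu(2y)$, we find that $y$ is $(j,c/2+3\lambda_j+1)$-good.

Start at a level $j$ with $2^j\geq c^*$ and descend to level $0$, rounding $c$ up to an even number at each step. We obtain a $(0,c)$-good element with $c\leq1+\sum_{j\geq0}2^{-j}(3\lambda_j+2)$. Now apply \eqref{eq:good} to the unit vectors.
\end{proof}

\begin{lemma}\label{lemma:many}
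For every integer matrix $(n_{i\nu})$ there is $\kappa$ with the following property. Consider the system $\sum_\nu n_{i\nu}x_\nu+u_i\geq0$, where $u_i\in G(\varphi_i)$. Let $f_\nu\in M$ be such that
\begin{enumerate}
\item[(a)] $f_\nu\leq\varphi_i$ whenever $n_{i\nu}\neq0$;
\item[(b)] for every $\nu$ the system contains rows $\pm x_\nu+H_\nu\geq0$, with $\varphi_i=f_\nu$ and $H_\nu\in\gen{f_\nu}$;
\item[(c)] $\sum k_iu_i\geq0$ in $G(\sum k_i\varphi_i)$ whenever $k_i\in\N$ and $\sum_ik_in_{i\nu}=0$ for all $\nu$.
\end{enumerate}
Then there are $x_\nu\in G(f_\nu)$ with $\sum_\nu n_{i\nu}x_\nu+u_i+\kappa\varphi_i\geq0$ in $G(\varphi_i)$ for all $i$.
\end{lemma}
\begin{proof}
Suppose first that there is one unknown, and drop the index $\nu$. The rows with $n_i=0$ hold by (c), and we discard them. For the others, (b) and (c) show that $u_i+|n_i|H+\varphi_i$ is the class of a generator $m_i$ of $\gen{\varphi_i}$. If $\sum k_in_i=0$, then $\sum k_i|n_i|H\leq\sum k_im_i$ in $M$, by (c) and (M3). The vectors $k$ in question form a finitely generated monoid. So, by refinement and (M2), all these inequalities remain true when the $m_i$ are replaced by suitable $m_i'\leq m_i$ in $\gen f$. Apply Lemma \ref{lemma:one} to the elements $m_i'-|n_i|H$ of $G(f)$, and note that they are at most $u_i+\varphi_i$ in $G(\varphi_i)$.

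In general, take finitely many generators $k$ of the monoid of those nonnegative combinations of rows in which only $x_1$ occurs, including the two rows from (b). Attach $\sum k_i\varphi_i$ to the combination $k$. The first case gives $x_1$ and a constant $\kappa_1$. The remaining system, with $u_i+n_{i1}x_1+\kappa_1\varphi_i$ in place of $u_i$, satisfies (a)--(c), and we use induction.
\end{proof}

For the next proposition, fix a finite set $\cJ$, finitely many variables $\nu$ and finitely many integer linear forms $\ell$ in these variables. Fix subsets $\sigma(\nu)$ and $\sigma(\ell)$ of $\cJ$ such that $\sigma(\nu)\subseteq\sigma(\ell)$ whenever $\nu$ occurs in $\ell$. Given $f_J\in M$ for $J\in\cJ$, put $f_\nu=\sum_{J\in\sigma(\nu)}f_J$ and $f_\ell=\sum_{J\in\sigma(\ell)}f_J$. The letter $\fa$ runs over the nonempty subsets of $\cJ$.

\begin{proposition}\label{prop:separate}
There is $\kappa$ with the following property. Let $f_J\in M$ and $x_\nu\in G(f_\nu)$ be such that $\ell(x)\geq0$ in $G(f_\ell)$ for all $\ell$. Then there are $h_\fa\in M$ with $h_{\{J\}}=f_J$, generators $y_{\fa J}\leq\kappa f_J$ of $\gen{h_\fa}$ for $J\in\fa$, and vectors $x^\fa$ over $G(h_\fa)$, such that
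\begin{enumerate}
\item[(a)] $x^\fa_\nu=0$ if $\fa\cap\sigma(\nu)=\emptyset$, and the other $x_\nu^\fa$ add up to $x_\nu$ in $G(f_\nu)$;
\item[(b)] $\ell(x^\fa)+\sum_{J\in\fa\cap\sigma(\ell)}y_{\fa J}\geq0$ in $G(h_\fa)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $O_\fa=\bigcap_{J\in\fa}\gen{f_J}$. Take as unknowns the $y_{\fa J}$ and the $x^\fa_\nu$ with $\fa\cap\sigma(\nu)\neq\emptyset$. Our system consists of the rows (b), the rows
\begin{equation}\label{eq:rows}
\textstyle\pm\bigl(x_\nu-\sum_\fa x^\fa_\nu\bigr)+f_\nu\geq0,\qquad f_J-y_{\fa J}\geq0,
\end{equation}
and rows bounding every unknown with index $\fa$ by $\pm H_\fa$, where $H_\fa\in O_\fa$ is yet to be chosen.

Consider a nonnegative combination of rows in which all unknowns cancel. Let $O$ be the sum of those $O_\fa$ for which a bounding row with index $\fa$ is used. The rows \eqref{eq:rows} contribute a constant $d=\lambda(x)+f\in G(f)$, where $\lambda$ is a linear form and $f$ collects the terms $f_\nu$ and $f_J$. We claim that the image of $d$ is full when computed in $M/O$.

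Otherwise, there is an ideal $\fp\supseteq O$ maximal with the property that $d$ is not full modulo $\fp$. Let us show that two nonzero ideals $I_1,I_2$ of $M/\fp$ have a nonzero intersection. We work in $M/\fp$. By maximality, $d+z_i=m_i$ in $G(f)$ for some $z_i\in I_i\cap\gen f$ and generators $m_i$ of $\gen f$. By (M3), $z_1+m_2=z_2+m_1$. If $I_1\cap I_2=0$, refinement gives $m_i=z_i+m$. Then $m$ has class $d$, and it generates $\gen f$ by distributivity. This is a contradiction.

The set $\fa=\{J:f_J\notin\fp\}$ is nonempty, since $f\notin\fp$. By what we have just shown, $O_\fa\not\subseteq\fp$, so no bounding row with index $\fa$ is used. As the $x_\nu^\fa$ cancel, $\lambda$ agrees on the variables that survive modulo $\fp$ with the combination of the forms $\ell$ used in the rows (b) with index $\fa$. As the $y_{\fa J}$ cancel, each of these $\ell$ has $f_\ell\in\gen f$ modulo $\fp$. Hence $\lambda(x)\geq0$ in $G(f)$ modulo $\fp$, and $d$ is full there. This proves the claim.

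It follows that $d+z\geq0$ in $G(f)$ for some $z\in O\cap\gen f$. Only finitely many combinations have to be considered, so for large $H_\fa$ condition (c) of Lemma \ref{lemma:many} holds. Here we attach $f_\nu$ and $f_J$ to the rows \eqref{eq:rows}. To the other rows and to the unknowns with index $\fa$ we attach an element $h_\fa$ such that $H_\fa\in\gen{h_\fa}$ and $h_\fa\leq f_J$ for $J\in\fa$. It exists by (M1), and we take $h_{\{J\}}=f_J$.

Lemma \ref{lemma:many} now solves the system up to errors with a bounded constant. By (M3) and refinement, the difference $x_\nu-\sum x^\fa_\nu$ is a sum over $J\in\sigma(\nu)$ of elements of $G(f_J)$ lying between $\pm\kappa'f_J$, with $\kappa'$ bounded. We add these to the $x_\nu^{\{J\}}$ and obtain (a). Next, write the value found for $y_{\fa J}$ as $a-b$ with $a,b\in\gen{h_\fa}$. By (M3), $a\leq b+\kappa'f_J$ in $M$, so this value is dominated in $G(h_\fa)$ by an element of $\gen{h_\fa}$ that lies below $\kappa'f_J$. Replace $y_{\fa J}$ by that element plus a bounded positive multiple of $h_\fa$, large enough to absorb the errors in (b).
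\end{proof}

\section{From frames to finite-dimensional representations}

For a finite-dimensional space or representation $B$, let $B^{(\infty)}=\bigcup_nB^n$ be the direct sum of countably many copies of $B$. A {\em pair} over a finite-dimensional frame $B$ is a finite-dimensional space $U$ with a subspace $W\subseteq U\otimes B$. A morphism of pairs is a linear map $\psi$ with $(\psi\otimes1)W\subseteq W'$. A pair is {\em reduced} if, for all $j$,
\begin{enumerate}
\item[(R1)] there is no $0\neq u\in U$ with $u\otimes A_j\subseteq W$;
\item[(R2)] there is no $0\neq\phi\in U^*$ with $(\phi\otimes1)W\subseteq A_j$.
\end{enumerate}
For $S\subseteq B^{(\infty)}$, we put $h_W(S)=\dim\bigl(W^{(\infty)}\cap(U\otimes S)\bigr)$.

\begin{lemma}\label{lemma:greedy}
Let $B,B'$ be finite-dimensional frames, and let the kernels $A_j$ in $B$ be pairwise incomparable. Let $S,S'\subseteq B^{(\infty)}\oplus B'$ be subspaces of the same finite dimension on which all $g_j$ are injective. There is $S^*$ such that $S\oplus S^*$ and $S'\oplus S^*$ are solutions. If $B'=0$, then moreover $h_W(S\oplus S^*)=h_W(S)$ and $h_W(S'\oplus S^*)=h_W(S')$ for all pairs satisfying (R1).
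\end{lemma}
\begin{proof}
We add the same vectors to $S$ and $S'$, in rounds. In one round we fix $j$ and a finite-dimensional $H$ containing the current $S$ and $S'$. As long as the spaces $g_jS$ and $g_jS'$, which have the same dimension, are smaller than $g_jH$, choose $b\in H$ with $g_jb$ outside both. Add the vector $b+a$, where $a$ lists a basis of $A_j$ in copies of $B$ not used so far. For $l\neq j$, the map $g_l$ remains injective because $A_j\not\subseteq A_l$. Looking at the new copies, we see from (R1) that $h_W$ does not change. Let the spaces $H$ exhaust the frame, and let every $j$ occur infinitely often.
\end{proof}

\begin{corollary}\label{coro:port}
Let $B$ be as above, and let $z$ span $R_j^\mp$. The frame $B^{(\infty)}\oplus R_j^\mp$ has a solution $S^0\oplus K(\zeta+z)$ with $S^0\oplus K\zeta\subseteq B^{(\infty)}$. The frame induced on $K\zeta$ modulo $S^0$ is $R_j^\pm$.
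\end{corollary}
\begin{proof}
Some $g_l$ vanishes on $z$ and some does not, so every solution has this form. If $g_lz=0$, then $g_l$ is bijective on $S^0\oplus K\zeta$. If $g_lz\neq0$, then $g_l$ maps $S^0$ onto $B_l^{(\infty)}$.
\end{proof}

\begin{lemma}\label{lemma:truncate}
Fix finitely many frames and test maps in $\cC$, and a functor $V:\cC\to\Vect$. Put $T=V^{(\infty)}$. For each frame, let $S^0\oplus R\subseteq T(B)$, where $\dim R<\infty$ and every $g_j$ is injective on $S^0$ and surjective on $S^0\oplus R$. Then there are $n$ and, for each frame, subspaces $S^1\oplus R\oplus F\subseteq V^n(B)$ with $S^1\subseteq S^0$, such that the following hold.
\begin{enumerate}
\item[(a)] For each test map $g$, the images of $U\otimes R$ and $U\otimes F$ in the cokernel of $V^n(X)\oplus(U\otimes S^1)\to V^n(Y)$ meet trivially. The kernel of the map from $U\otimes R$ to this cokernel is the same as for $T$ and $S^0$.
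\item[(b)] There is an induced frame on $R\oplus F$ modulo $S^1$. It is the direct sum of a frame on $F$ and the frame induced on $R$ modulo $S^0$.
\end{enumerate}
We may require $S^1$ to contain a given finite-dimensional subspace of $S^0$, and $F$ to lie in a given subspace of finite codimension that contains $S^0$.
\end{lemma}
\begin{proof}
Include the $g_j$ among the test maps. For each $g$, let $Y_0$ be the image of $T(X)\oplus(U\otimes S^0)$. Choose $Y'\supseteq Y_0$ of finite codimension in $T(Y)$ with $Y'\cap g(U\otimes R)\subseteq Y_0$. Choose $H\supseteq S^0$ of finite codimension in $T(B)$, inside the given subspace, with $H\cap R=0$ and $g(U\otimes H)\subseteq Y'$ for all $g$.

Take $S^1$ and $n$ so large that $Y_0\cap g(U\otimes R)$ lies in the image $Y_1$ of $V^n(X)\oplus(U\otimes S^1)$, and that $H+R+\ker V^n(g_j)=T(B)$ for all $j$. Let $F$ be a complement of $S^1$ in $H\cap V^n(B)$. An element of $g(U\otimes R)$ that lies in $Y_1+g(U\otimes F)$ lies in $Y'$, hence in $Y_0$, hence in $Y_1$. This gives (a). Each $g_j$ maps $S^1\oplus R\oplus F$ onto $V^n(B_j)$, so (b) follows from (a).
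\end{proof}

\begin{lemma}\label{lemma:rigid}
Let $(U,W)$ and $(U',W')$ be reduced pairs over a balanced frame $B$. Suppose that, for every $n$, the number $h_W(S)-h_{W'}(S)$ is the same for all solutions $S$ of $B^n$. Then the pairs are isomorphic.
\end{lemma}
\begin{proof}
We may assume that the $A_j$ are distinct, hence incomparable, and that they are proper, since otherwise $U=U'=0$. Let $(U_0,W_0)$ be a pair satisfying (R2). A basis of $W_0$ is an element $w\in U_0\otimes B^k$. By (R2), $\phi\mapsto(\phi\otimes1)w$ maps $U_0^*$ isomorphically onto a subspace on which all $g_j$ are injective. The value of $h_W$ on this subspace is $\dim\Hom(W_0,W)$, and likewise for $W'$.

Lemma \ref{lemma:greedy}, applied to the zero subspace, yields another such subspace of the same dimension on which $h_W$ and $h_{W'}$ vanish. Applied again, it yields solutions $S,S'$ of $B^{(\infty)}$ such that $S^0=S\cap S'$ has finite codimension in both and
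$$
h_W(S)-h_W(S')=\dim\Hom(W_0,W),
$$
and likewise for $W'$.

Write $S+S'=S^0\oplus R$, and apply Lemma \ref{lemma:truncate} to the quotient maps by $W$ and $W'$. The frames $B^n$ and $R$ are balanced, so $F$ has a solution $S^F$. Replace $S$ by the solution $S^1\oplus(S\cap R)\oplus S^F$ of $B^n$, and similarly $S'$. By part (a) of that lemma, the above differences do not change. Therefore $\dim\Hom(W_0,W)=\dim\Hom(W_0,W')$ for all $W_0$ satisfying (R2).

The class of these pairs is closed under sums, summands and cokernels. Let $W\to W'^{\,k}$ be given by a basis of $\Hom(W,W')$, and let $Q$ be its cokernel. In the exact sequence
$$
0\to\Hom(Q,X)\to\Hom(W'^{\,k},X)\to\Hom(W,X),
$$
the last map is onto for $X=W'$. Counting dimensions, it is onto for $X=W$. So $W$ is a summand of $W'^{\,k}$. By symmetry and the Krull--Schmidt theorem, either $U=U'=0$ or the two pairs have a nonzero common summand. We cancel it and use induction.
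\end{proof}

A {\em represented category} is a category $\cC$ with a jointly faithful class $\cV$ of functors $\cC\to\Vect$, closed under isomorphisms and finite direct sums. A {\em definable subspace} of an object is a family $V\mapsto V(\pi)(\ker V(\phi))$, where $\pi,\phi$ are morphisms. Definable subspaces are closed under sums, intersections, images and preimages. Let $D(\cV)$ be the monoid of all functions $\dim W-\dim W'$ on $\cV$, where $W'\subseteq W$ are definable subspaces.

Let $A_0,\dots,A_m$ be definable subspaces of $B$ with the same dimension function. Let $\cV'$ consist of all $(V,S)$, where $V\in\cV$ and $S$ is a common complement of the $A_j(V)$. It represents the category generated by $\cC$ and the projections onto $S$ along the $A_j$.

\begin{proposition}\label{prop:reflect}
If a function in $D(\cV')$ does not depend on $S$, then it belongs to $D(\cV)$.
\end{proposition}
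\begin{proof}
A {\em system} $\tau=(U,Z,\gamma)$ consists of a morphism $\gamma:X\to U\otimes B$ of $\cC$ and a subspace $Z$ of $X$ definable over $\cC$. For $U_0\subseteq U$, put
$$
h_\tau=\dim\bigl(Z\cap\gamma^{-1}(U\otimes S)\bigr),\quad
\theta_\tau(U_0)=\dim\bigl(Z\cap\gamma^{-1}(U_0\otimes B)\bigr)-\dim U_0\dim A_0 .
$$
For a function $c$ on $\cV$, write $\tau\leq_c\tau'$ if there is a monotone map $\mu$ from the subspaces of $U$ to those of $U'$ such that $\theta_{\tau'}(\mu U_0)+c-\theta_\tau(U_0)\in D(\cV)$ for all $U_0$. These relations compose, and the subscripts add.

Every subspace definable over $\cV'$ is the image of some $Z\cap\gamma^{-1}(U\otimes S)$ under a morphism $\pi$ of $\cC$. Let the given function $c$ come from two nested subspaces, the larger given by $\tau,\pi$ and the smaller by $\tau',\pi'$. Put
$$
\tau_1=\bigl(U\oplus U',\,\{(z,z')\in Z\oplus Z':\pi z=\pi'z'\},\,\gamma\oplus\gamma'\bigr),\quad
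\tau_2=\tau\oplus(U',Z'\cap\ker\pi',\gamma').
$$
The projection $(z,z')\mapsto z$ shows that $c=h_{\tau_2}-h_{\tau_1}$. It also shows that $\tau_1\leq_0\tau_2$, with $\mu U_0=\mathrm{pr}_U(U_0)\oplus(U_0\cap U')$.

Call $\tau'$ a reduction of $\tau$ if, for some function $d$ on $\cV$, we have $h_\tau=h_{\tau'}+d$ and $\tau\leq_d\tau'\leq_{-d}\tau$. Replacing $Z$ by its image $W\subseteq U\otimes B$ is a reduction. There are two more.

Suppose that $u\otimes A_j\subseteq W$ on all of $\cV$, with $u\neq0$. Pass to the image of $W$ in $(U/Ku)\otimes B$, and take $d=\dim(W\cap(u\otimes B))-\dim A_j$. The equation for $h$ holds because $A_j\oplus S=B$. On subspaces containing $u$, the two functions $\theta$ differ by $d$. Adding $u$ to a subspace increases $\theta$ by an element of $D(\cV)$. So this is a reduction.

Suppose that $(\phi\otimes1)W\subseteq A_j$ on all of $\cV$, with $\phi\neq0$. Pass to $W\cap(\ker\phi\otimes B)$, and take $d=0$. The function $h$ is unchanged because $A_j\cap S=0$. Intersecting a subspace with $\ker\phi$ increases $\theta$ by an element of $D(\cV)$. So this is a reduction too.

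Reduce $\tau_1,\tau_2$ as far as possible, to $W_1,W_2$, with $h_{\tau_i}=h_{W_i}+d_i$. Consider the spaces of morphisms between the $W_i$, and the spaces of vectors $u$ and $\phi$ as above. Each is an intersection, over $V\in\cV$, of subspaces of a finite-dimensional space. Since $\cV$ is closed under sums, all these intersections are attained at a single $V$. Lemma \ref{lemma:rigid}, applied at this $V$, shows that $W_1\cong W_2$ on all of $\cV$. Hence $c=d_2-d_1$ and
$$
W_1\leq_{-d_1}\tau_1\leq_0\tau_2\leq_{d_2}W_2\cong W_1 .
$$
The resulting monotone map $\mu$ acts on a lattice of finite length, so it has a fixed point. At this point we read off $c\in D(\cV)$.
\end{proof}

The following categories will carry the failure of cancellation in $M$. Given distinct {\em marked points} $\lambda_1,\dots,\lambda_m\in K$, make $K^2$ a frame by $g_0(x,y)=x$ and $g_j(x,y)=y-\lambda_jx$.

\begin{definition}
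Take a product of copies of $\Vect$, with simple objects $C$ and $Z_k$, where $k$ runs over some of the symbols $(j,\pm)$. Omitted $Z_k$ are read as zero. Let $F_k$ be finite-dimensional frames with the same numbers $\rho_l$ as the corresponding ports $R_k$. A {\em block} is the category obtained by adjoining a solution of
$$
\textstyle(K^2\otimes C)\oplus\bigoplus_k(F_k\otimes Z_k).
$$
The block is {\em standard} if $F_k=R_k$ for all $k$.
\end{definition}

In a standard block, the solution is the graph of a morphism $\tau:C\oplus\bigoplus Z_j^-\to C\oplus\bigoplus Z_j^+$. Condition $j$ says that the compression of $\tau-\lambda_j1_C$ to $C\oplus Z_j^-\to C\oplus Z_j^+$ is invertible.

\begin{proposition}\label{prop:block}
Let $\alpha$ be a morphism of a standard block. There are $n\in\N$ and a functor to another block, given on objects by $C\mapsto C\oplus\bigoplus_kZ_k^n$ and $Z_k\mapsto Z_k$, which resolves $\alpha$.
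\end{proposition}
\begin{proof}
We may assume that $\alpha=g(S)$. The $C$-component of $g$ is a linear map $g^C:X\oplus(U\otimes K^2)\to Y$. Restricting it to the graph of an indeterminate $s$ gives a matrix $g^C(s)$ over $K[s]$. Let $\chi$ be the product of its nonzero invariant factors. Adding marked points, with no new objects $Z_k$, we may assume that all roots of $\chi$ are marked.

Put $T=K^{(\infty)}$. For each $k$, Corollary \ref{coro:port} gives a solution $S_k^0\oplus K(\zeta_k+z_k)$ of $(K^2\otimes T)\oplus R_k$. If $k$ has sign $+$, then $S_k^0\oplus K\zeta_k$ is the graph of an operator $s_k$ on $T$, and all $s_k-\lambda_j$ are surjective. If $k$ has sign $-$, then $S_k^0$ is the graph of an operator $s_k$, and all $s_k-\lambda_j$ are injective, with cokernels of dimension at most one.

Apply Lemma \ref{lemma:truncate} to $g^C$ and $R=K\zeta_k$, with a common $n$. We require
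$$
F_k\subseteq\{(x,y):y-s_kx\in\chi(s_k)T\},
$$
and we specify below how large $S_k^1$ must be. Since $K^2$ is balanced, $\rho_l(F_k)=\rho_l(R_k)$. So the $F_k$ define a block; let $S'$ be its solution. Our functor sends $C$ to $C^\sharp=C\oplus\bigoplus(K^n\otimes Z_k)$ and $S$ to the solution
$$
\textstyle S'\oplus\bigoplus_k\bigl(S_k^1\oplus K(\zeta_k+z_k)\bigr)\otimes Z_k .
$$
Call a morphism scalar if it comes from the product of copies of $\Vect$. Cokernels of scalar morphisms are objects. By Lemma \ref{lemma:truncate}(a), the cokernel of the image of $\alpha$ is the sum of such a cokernel and of the cokernel $Q$ of the restriction of $g^C$ to $S'\oplus\bigoplus(S_k^1\oplus K\zeta_k)\otimes Z_k$.

Omit from the last subobject the $\zeta_k$ of sign $-$. What remains is the graph of an endomorphism $s$ of $C^\sharp$. For a divisor $\psi$ of $\chi$, consider the natural scalar morphism
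$$
\textstyle\pi_\psi:C^\sharp\to\bigoplus_k\bigl(T/\psi(s_k)T\bigr)\otimes Z_k .
$$
By the choice of $F_k$, it intertwines $s$ with the $s_k$. We claim that the kernel of $\pi_\psi$ is the image of $\psi(s)$, as modules.

The cokernel of $s-\lambda_j$ is $Z_j^-$, represented by $g_j\zeta_k$ for $k=(j,-)$, and this vector is not in $(s_k-\lambda_j)T$. So the claim holds for linear $\psi$. Let $\psi=(s-\lambda_j)\psi_1$ and $\pi_\psi x=0$. Then $x=(s-\lambda_j)x'$ by the linear case. Only the $k$ of sign $-$ contribute to $\pi_\psi$, and for them $s_k-\lambda_j$ is injective. Hence $\pi_{\psi_1}x'=0$, and the claim follows by induction.

By the Smith normal form, an invertible polynomial matrix $P(s)$ followed by scalar morphisms identifies the cokernel of $g^C(s)$ with an object. Now $Q$ is the quotient of this object by the images of the $g^C(U\otimes\zeta_k)\otimes Z_k$. Take $S_k^1$ so large that $P(s)$ acts on these vectors as $P(s_k)$ does. Then $Q$ is the cokernel of a scalar morphism.
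\end{proof}

\section{From separative monoids to regular rings}

\begin{theorem}\label{thm:main}
Let $M$ be a countable separative conical refinement monoid and let $K_0$ be a countable field. There is a countable regular $K_0$-algebra $R$ with $\Mon(R)\cong M$. If $M=\gen u$, then $R$ can be chosen unital, with $[R]$ corresponding to $u$.
\end{theorem}

We work over the algebraic closure $K$ of $K_0$. The proof rests on five lemmas about the following structures.

\begin{definition}
A {\em cell} consists of a countable represented category $(\cC,\cV)$ and the following data:
\begin{itemize}
\item a finitely generated pure subgroup $\Lambda$ of the group of integer-valued functions on $\cV$ that are additive on direct sums, containing $\dim X$ for every object $X$;
\item a finite generating set $\Gamma$ of $\Lambda$, on which some homomorphism $\Lambda\to\Z$ is strictly positive;
\item an element $0\neq u\in M$ and a homomorphism $p:\Lambda\to G(u)$.
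\end{itemize}
A {\em point} is a homomorphism $\Lambda\to\Z$ that is nonnegative on $\Gamma$. We require that
\begin{enumerate}
\item[(C1)] $D(\cV)\cap\Lambda\subseteq\N\Gamma$;
\item[(C2)] every point is the evaluation at some $V\in\cV$;
\item[(C3)] $p(s)$ is full for every $s\in\Gamma$.
\end{enumerate}
\end{definition}

By (M3), $p$ induces a homomorphism $\N\Gamma\to M$, also denoted by $p$, which maps nonzero elements to generators of $\gen u$. The {\em value} of an object is $|X|=p(\dim X)$. The category $\Vect$, with any nonzero value for its simple object, is a {\em trivial cell}.

A {\em valued block} is a block with nonzero values for its basic objects, such that $|Z_k|\in\gen{|C|}$ and $|C|+|Z_j^+|=|C|+|Z_j^-|$. A {\em stage} is obtained from a finite product of cells and valued blocks by adjoining finitely many isomorphisms between nonzero objects of equal value. Values are extended additively to all objects.

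Regard the basic objects of the blocks as trivial cells. Then a stage is $\cR=\cC\gen{B^r}$, where $\cC$ is a product of cells $c$. We put $\Lambda=\bigoplus\Lambda_c$ and $\Gamma=\bigcup\Gamma_c$. Purity, (C1) and (C2) pass to the product. From now on, $j$ runs over the nonzero indices of all the frames, and $\rho_j=\dim B_j-\dim B_0\in\Lambda$. Note that $|B_j|=|B_0|$.

The {\em principal objects} of a frame are $P$ and $Q$ for an isomorphism $P\cong Q$, and $C$ for a block. The value of each generates $\gen{|B|}$. A set $J$ of cells {\em meets} an object if the object has a nonzero component in $J$. It meets $j$ if it meets the frame of $j$. We call $J$ {\em admissible} if, whenever it meets a frame, it meets all its principal objects.

For an admissible $J$, fix a functor $V_J\in\cV$ that vanishes outside $J$ and is strictly positive on $\Gamma_c$ for $c\in J$. Every frame $V_J(B)$ is either zero or has pairwise incomparable kernels.

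\begin{lemma}\label{lemma:values}
Isomorphic objects of a stage have the same value.
\end{lemma}
\begin{proof}
This is clear in a cell. Let $X\cong Y$ in a block. Every balanced choice of dimensions gives a functor to $\Vect$. So $X$ and $Y$ contain $C$ equally often, and their formal difference is an integer combination of the $Z_j^+-Z_j^-$. If they contain $C$, this gives $|X|=|Y|$. If they do not, use Lemma \ref{lemma:greedy}: it gives representations with $C$ of infinite dimension and the $Z_k$ of arbitrary finite dimensions. Hence $X$ and $Y$ have the same multiplicities.

Let $X\cong Y$ in a stage. By Example \ref{ex:iso}, we can pass from $X$ to $Y$, over the product of the cells and blocks, by successively replacing direct summands $P_i$ by $Q_i$, where $|P_i|=|Q_i|$. Then $X\oplus\bigoplus Q_i\cong Y\oplus\bigoplus P_i$ in that product, so $|X|+\sum|P_i|=|Y|+\sum|P_i|$.

The set $J$ of cells with $u_c\notin\gen{|X|}$ is admissible. By Lemma \ref{lemma:greedy}, $V_J^{(\infty)}$ extends to a representation of the stage. It vanishes on $X$, hence on the summands $P_i$ of $X$. So $|P_i|\in\gen{|X|}$ and, by symmetry, $|P_i|\in\gen{|Y|}$. Now use separativity.
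\end{proof}

A {\em type} of a stage is a pair $(J,t)$ with the following properties. First, $t$ is a point which, on each $\Gamma_c$, is either zero or strictly positive; the cells of the second kind form the set $\supp t$. Second, $J$ is disjoint from $\supp t$, and both $J$ and $J'=J\cup\supp t$ are admissible. Third, $t(\rho_j)=0$ whenever $J$ does not meet $j$. We call $j$ and its frame {\em active} if $J'$ meets $j$ and $J$ does not. Put $\|t\|=1+\sum_j|t(\rho_j)|$.

\begin{lemma}\label{lemma:types}
Let $N\in\N$. There are finitely many types $(J_i,t_i)$ and elements $e_i\in M$ such that, for every cell $c$ and every $s\in\Gamma_c$,
$$
p(s)=\sum_it_i(s)e_i+\sum_{i:\,c\in J_i}N(\|t_i\|+1)e_i+m_s,\qquad m_s\in\Bigl\langle\sum_{i:\,c\in J_i}e_i\Bigr\rangle .
$$
\end{lemma}
\begin{proof}
Suppose not. By Zorn's lemma, we may pass to a quotient of $M$ in which there is no such decomposition, while there is one in every proper quotient. Write $a\perp e$ if $a$ and $e$ have no nonzero common lower bound.

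Choose rapidly increasing integers $0=L_0<\dots<L_{|\Gamma|+1}=L$ and an element $e\neq0$. For each $s\in\Gamma$ in turn, let $n_s$ be the largest $n\leq L$ such that $ne'\leq p(s)$ for some $0\neq e'\leq e$, and replace $e$ by such an $e'$. In the end $p(s)=n_se+w_s$, where $w_s\perp e$ if $n_s<L$. For some $k$, no $n_s$ lies strictly between $L_k$ and $L_{k+1}$. Call $s$ small if $n_s\leq L_k$, and large otherwise. We claim:
\begin{equation}\label{eq:count}
\textstyle\text{if the $s_i$ are small and }me\leq\sum p(s_i),\text{ then }m\leq\sum n_{s_i}.
\end{equation}
Indeed, $me\leq ne$ for $n=\sum n_{s_i}$, and the case $n=0$ is clear. If $m>n>0$, then (M1) and the pigeonhole principle give $e'\neq0$ with $2e'\leq e$. This contradicts the maximality of a nonzero $n_{s_i}$.

The elements $p(s)$, $s\in\Gamma_c$, are bounded by fixed multiples of one another. They are also bounded by fixed multiples of the value of every principal object of a frame that $c$ meets. So, if the $L_k$ grow fast enough, \eqref{eq:count} has the following consequences. In each cell, the generators are all small or all large, and either all or none have $n_s=0$. The set $J$ of large cells is admissible, and so is the set of cells with $n_s\neq0$. On the small cells, $s\mapsto n_s$ extends to a point $t$, and $t(\rho_j)=0$ if $J$ does not meet $j$. Thus $(J,t)$ is a type. We may also assume that $L_{k+1}\geq N(\|t\|+1)$.

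Split off from each $p(s)$ the term belonging to $(J,t)$ and $e$. This leaves $p'(s)$, with $p'(s)\perp e$ for small $s$. Modulo $\gen e$ we have $p'(s)=p(s)$, so the $p'(s)$ have a decomposition of the required form there. By refinement and (M1), after removing elements of $\gen e$ from the $e_i$, it lifts to a decomposition of the $p'(s)$ with $m_s\in\gen{e+\sum_{c\in J_i}e_i}$. For $c\notin J$ we have $m_s\perp e$, so $e$ can be omitted here. Adding the type $(J,t)$, we obtain a decomposition of the $p(s)$, a contradiction.
\end{proof}

Let $\cJ$ be the set of nonempty admissible sets. Given $f_J\in M$ for $J\in\cJ$, let $f_c$ be the sum of the $f_J$ with $c\in J$, and let $f_j$ be the sum of those with $J$ meeting $j$.

\begin{lemma}\label{lemma:atoms}
Let $N\in\N$, and let $n(J,t)\in\N$ be given for every type. There are finitely many types $(J_i,t_i)$, elements $f_J$ and $d_i$, elements $a_{ij},b_{ij}\in\gen{d_i}$ for the $j$ active for $(J_i,t_i)$, and homomorphisms $q:\Lambda_c\to G(f_c)$ with the following properties. Put $e_i=d_i+n(J_i,t_i)\sum_j(a_{ij}+b_{ij})$. Then
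\begin{enumerate}
\item[(a)] $\gen{u_c}=\gen{f_c+\sum_{c\in\supp t_i}e_i}$, and $p=q+\sum t_ie_i$ as maps $\Lambda_c\to G(u_c)$;
\item[(b)] $q(s)\geq Nf_c$ in $G(f_c)$ for $s\in\Gamma_c$;
\item[(c)] $d_i+a_{ij}=d_i+b_{ij}$;
\item[(d)] $q(\rho_j)+\sum_it_i(\rho_j)e_i=\sum_i(a_{ij}-b_{ij})$ in $G(f_j)$;
\item[(e)] $\sum_{J_i=J}\|t_i\|e_i+\sum_{J_i'=J}\sum_j(a_{ij}+b_{ij})\leq f_J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{lemma:types}, and denote its elements by $e_i^\circ$. Let $h_c$ and $h_j$ be the sums of the $e_i^\circ$ with $c\in J_i$ and with $J_i$ meeting $j$, respectively. Since $\Lambda_c$ is free, $p-\sum t_ie_i^\circ$ lifts to a homomorphism $q^\circ:\Lambda_c\to G(h_c)$. Consider
$$
q^\circ(s)-\sum_{c\in J_i}N(\|t_i\|+1)e_i^\circ-m_s\in G(h_c),\qquad
q^\circ(\rho_j)+\sum_it_i(\rho_j)e_i^\circ\in G(h_j).
$$
The first element vanishes once we add to $h_c$ the $e_i^\circ$ with $c\in\supp t_i$. The second vanishes once we add to $h_j$ the $e_i^\circ$ for which $j$ is active.

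Apply Lemma \ref{lemma:descent} to all these elements in turn, with $N_i=n(J_i,t_i)+N+1$, each time using what remains of the $e_i^\circ$. We obtain $e_i^\circ=d_i^\circ+N_iy_i$ with $\gen{d_i^\circ}=\gen{e_i^\circ}$, where $y_i$ is the sum of all the $a_i+b_i$ produced. Let $a_{ij},b_{ij}$ be those produced for $j$. Put
$$
e_i=d_i^\circ+n(J_i,t_i)y_i,\quad q=q^\circ+(N+1)\sum t_iy_i,\quad f_J=\sum_{J_i=J}\|t_i\|e_i^\circ+\sum_{J_i'=J}y_i .
$$
Then $e_i$ has the stated form with $d_i\geq d_i^\circ$, and (c) holds by separativity. Properties (a), (d) and (e) are immediate. For (b), use $y_i\leq e_i^\circ$ if $c\in J_i$, and $t_i(s)\geq1$ if $c\in\supp t_i$.
\end{proof}

\begin{lemma}\label{lemma:cell}
For every morphism $\alpha$ of a cell, there is a value-preserving functor to a product of cells which resolves $\alpha$.
\end{lemma}
\begin{proof}
Adjoin a complement of the kernel of $\alpha$, and then a complement of its image. By Proposition \ref{prop:reflect}, we still have a cell, with the same $\Lambda$, $\Gamma$ and $p$. Adjoin the corresponding generalized inverse $\beta$ of $\alpha$, and the image $Q$ of $1-\alpha\beta$ as a new object. Both are definable, so $D(\cV)$ does not change. It remains to give a value to $Q$.

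Let $\Lambda'$ be the pure closure of $\Lambda+\Z\dim Q$. It is finitely generated, since finitely many evaluations separate its elements. We may assume that $\Lambda'=\Lambda\oplus\Z x$.

For a large $k$, the set $\Gamma^+=\Gamma\cup\{ks-s':s,s'\in\Gamma\}$ can replace $\Gamma$ in the original cell. The nonzero elements of the real cone of $\Gamma$ are interior to that of $\Gamma^+$. By the conductor lemma, all but finitely many lattice points of the former cone lie in $\N\Gamma^+$.

By purity, the evaluations generate the dual group of $\Lambda'$. Choose finitely many nonzero evaluations that generate it and whose restrictions to $\Lambda$ generate the monoid of points of $\Gamma$. Let $\Omega$ be their real cone, and let $\Theta$ be the monoid of all $\lambda\in\Lambda'$ that are nonnegative on $\Omega$. The total dimension $\delta\in\Lambda$ of the old basic objects is positive on $\Omega\setminus\{0\}$, so $\Theta$ generates $\Lambda'$. Choose a lattice point $w$ in the interior of $\Omega$ such that all lattice points of $w+\Omega$ are evaluations. Then
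$$
\Theta'=(D(\cV)\cap\Lambda')\cup\{\lambda\in\Theta:w(\lambda)\geq n\}
$$
is a cofinite submonoid of $\Theta$, so it has a finite generating set $\Gamma'$ of nonzero elements. As $\Theta\cap\Lambda$ lies in the real cone of $\Gamma$, condition (C1) gives $\Theta'\cap\Lambda\subseteq\N\Gamma^+$ for large $n$. Let $\kappa$ be the constant of Lemma \ref{lemma:one} for the coefficients of $x$ in the elements of $\Gamma'$.

Apply Lemma \ref{lemma:atoms} to the original cell, with $\Gamma^+$, no frames and a large $N$. We get $p=q+\sum t_ie_i$, where $q:\Lambda\to G(f)$ and $q-(\kappa+2)wf$ is nonnegative on $\Gamma^+$. By Lemma \ref{lemma:one}, the latter map extends to $q':\Lambda'\to G(f)$ with $q'\geq-\kappa f$ on $\Gamma'$. Put $p'=q'+(\kappa+2)wf$. It extends $q$.

If $f\neq0$, we make $\cC\times\Vect$ a cell. Its group is $\Lambda'\oplus\Z\varepsilon$, where $\varepsilon$ is the dimension in the second factor, and we put $p'(\varepsilon)=f$. Its generators are
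$$
\lambda-w(\lambda)\varepsilon\quad(\lambda\in\Gamma'),\qquad\varepsilon,\qquad k'\varepsilon-\delta,
$$
with $k'$ large. The homomorphism $(2w,1)$ is strictly positive on them, and $p'\geq f$ on them. Condition (C1) is clear. A point that vanishes at $\varepsilon$ is zero, and any other point has its first component in $w+\Omega$. So (C2) holds.

The required functor is the inclusion into this cell, together with functors realizing the $t_i$, with values in trivial cells of value $e_i$. Factors of value zero are omitted. Values are preserved by Lemma \ref{lemma:atoms}(a) and (M3).
\end{proof}

\begin{lemma}\label{lemma:step}
For every morphism $\alpha$ of a stage $\cR$, there is a value-preserving functor to another stage which resolves $\alpha$.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:linear}, we may assume that $\alpha=g(S)$.

\smallskip
{\em Step 1: adding ports.} Let $k$ run over the triples $(J,j,\pm)$, where $J\in\cJ$ meets $j$. In $V_J^{(\infty)}$, choose for the frame of $j$ subspaces $S^0\oplus R$ inducing the port $R_j^\pm$, by Corollary \ref{coro:port}. For the other frames, choose a solution $S^0$ and put $R=0$. Lemma \ref{lemma:truncate}, applied to $g$, gives a multiple $V_k$ of $V_J$ and, for each frame, subspaces $S_k^1\oplus R_k\oplus F_k\subseteq V_k(B)$.

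Let $\tilde\cC$ be the product of $\cC$ and copies of $\Vect$ with simple objects $E_k$ and $Z_k$. Let $\cS$ be obtained from $\tilde\cC$ by adjoining solutions $\tilde S$ of the frames
$$
\textstyle\tilde B=B\oplus\bigoplus_k(F_k\otimes E_k)\oplus\bigoplus_k(R_k\otimes Z_k).
$$
Let $\cS'$ be obtained from $\cS$ by adjoining isomorphisms $Z_k\cong E_k$. By Lemma \ref{lemma:truncate}(b), there is a functor $\cR\to\cS'$ with
$$
\textstyle X\mapsto X\oplus\bigoplus_k(V_k(X)\otimes E_k),\qquad S\mapsto\tilde S\oplus\bigoplus_k(S_k^1\otimes E_k).
$$
By Lemma \ref{lemma:truncate}(a), the cokernel of $V_k(X)\oplus(U\otimes S_k^1)\to V_k(Y)$ is a direct sum $N_k\oplus N_k'$, where $U\otimes F_k$ maps to $N_k$ and $U\otimes R_k$ maps to $N_k'$. So the image of $\alpha$ has the same cokernel as the morphism
$$
\textstyle\tilde\alpha:X\oplus(U\otimes\tilde S)\to Y\oplus\bigoplus_k(N_k\otimes E_k)\oplus\bigoplus_k(N_k'\otimes Z_k),
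$$
which belongs to $\cS$.

Let $\tilde\Lambda$ and $\tilde\Gamma$ be $\Lambda$ and $\Gamma$ with the dimensions of $E_k$ and $Z_k$ added. We denote these dimensions by the same letters. For the new frames,
\begin{equation}\label{eq:rho}
\tilde\rho_j=\rho_j+\sum_k\rho_j(F_k)E_k+\sum_k\rho_j(R_k)Z_k,\qquad\rho_j(F_k)+\rho_j(R_k)=\rho_j(V_k).
\end{equation}
Call a homomorphism on $\tilde\Lambda$ balanced if it vanishes on all $\tilde\rho_j$. The generator $Z_{J,j,\pm}$ occurs only in $\tilde\rho_j$, with coefficient $\pm1$. Say that $\Gamma_c$ for $c\in J$, and $E_k,Z_k$ for $k=(J,j,\pm)$, {\em belong} to $J$. For every $J\in\cJ$ we can fix a balanced point $w_J$ that is positive on the generators belonging to $J$ and zero on the others.

\smallskip
{\em Step 2: three kinds of functors that resolve $\tilde\alpha$.}

(i) A balanced point gives a functor $\cS\to\Vect$, by (C2).

(ii) Let $(J,t)$ be a type. Make $t$ a balanced point by giving dimension $|t(\rho_j)|$ to $Z_{J,j,+}$ or $Z_{J,j,-}$, for each $j$ that $J$ meets. Realize this point by $V$. We define a functor from $\cS$ to a standard block. It sends $X$ to $V(X)\otimes C$, except that $Z_{J',j,\pm}$ goes to $Z_j^\pm$ for active $j$. For a frame that is not active, we tensor any solution of $V(\tilde B)$ with $C$.

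For an active frame, $V(B)$ is balanced and has distinct kernels. Take a solution $S$, a vector $b$ whose projections to $S$ along these kernels are distinct, and a hyperplane $S^1$ of $S$ containing no nonzero difference of these projections. The frame induced on $(S+Kb)/S^1$ is a plane whose kernels are distinct lines. Identify these planes with $K^2$ so that all the lines, over all active frames, are the graphs of distinct scalars. These scalars are the marked points of our block. Let $\tau$ be the morphism whose graph is the solution of the block. For each active frame, the graph of the compression of $\tau$ to $C$ and the objects $Z_j^\pm$ of that frame solves the induced frame. This defines the functor.

Compose it with a functor from Proposition \ref{prop:block} that resolves the image of $\tilde\alpha$, and let $n(J,t)$ be the resulting number $n$.

(iii) Let $\emptyset\neq\fa\subseteq\cJ$ and $h\neq0$. Let $x:\tilde\Lambda\to G(h)$ be balanced, full on the generators belonging to members of $\fa$, and zero on the others. Take the product of the corresponding factors of $\tilde\cC$ and restrict to its balanced representations.

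Using the objects $Z_{J,j,\pm}$, every additive function on the balanced representations extends to all representations, uniquely up to an integer combination of the $\tilde\rho_j$. Hence the image of $\tilde\Lambda$ is pure, $x$ descends to it, and the images of the generators satisfy (C1)--(C3). The point $\sum_{J\in\fa}w_J$ is strictly positive on them. By Proposition \ref{prop:reflect}, all this remains true after adjoining solutions of the frames, one at a time. We obtain a functor from $\cS$ to a cell with $p=x$. Compose it with a functor from Lemma \ref{lemma:cell}.

\smallskip
{\em Step 3: distributing the values.} We shall use Proposition \ref{prop:separate}. The variables are the $E_k$, the $Z_k$ and bases of the $\Lambda_c$. The forms are the elements of $\tilde\Gamma$ and the $\pm\tilde\rho_j$. For variables and generators, $\sigma$ is the set of those $J$ to which their factor belongs. For $\pm\tilde\rho_j$, it is the set of those $J$ that meet $j$. Let $\kappa$ be the resulting constant, and put $N_0=6\cdot2^{|\cJ|}\kappa$. Choose $N_1$ large compared with $N_0$, and then $N$ large compared with $N_1$. Apply Lemma \ref{lemma:atoms} with $N$ and the numbers $n(J,t)$.

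For each $i$, take the functor (ii) of $(J_i,t_i)$, with values $|C|=d_i$, $|Z_j^+|=a_{ij}$ and $|Z_j^-|=b_{ij}$. Here and below, basic objects and factors of value zero are sent to zero. By Lemma \ref{lemma:atoms}(c), the targets are valued blocks. These functors together give an object $X$ of $\cC$ the value $\sum t_i(\dim X)e_i$. For $k=(J,j,\pm)$ they give $Z_k$ a value $z_k$, and $z_k\leq f_J$ by Lemma \ref{lemma:atoms}(e). Define
$$
x(E_k)=N_1f_J,\qquad x(Z_k)=N_1f_J-z_k,\qquad x(\lambda)=q(\lambda)-\sum_k\lambda(V_k)\,x(E_k)
$$
for $\lambda\in\Lambda_c$. By \eqref{eq:rho} and Lemma \ref{lemma:atoms}(d), $x(\tilde\rho_j)=0$ in $G(f_j)$. By Lemma \ref{lemma:atoms}(b) and the choice of $N_1$ and $N$, the vector $x-N_0\sum_Jw_Jf_J$ is nonnegative on $\tilde\Gamma$. Proposition \ref{prop:separate} writes it as $\sum x^\fa$, with elements $h_\fa$ and $y_{\fa J}$.

We now correct the $x^\fa$. By Proposition \ref{prop:separate}(b), (M3) and refinement,
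$$
x^\fa(\tilde\rho_j)=\sum_J\bigl(v^+_{\fa Jj}-v^-_{\fa Jj}\bigr),\qquad y_{\fa J}\leq v^\pm_{\fa Jj}\leq4y_{\fa J}\ \text{ in }M,
$$
where $J$ runs over the members of $\fa$ that meet $j$. Subtract $v^\pm_{\fa Jj}$ from $x^\fa(Z_{J,j,\pm})$, and add $6\sum_{J\in\fa}w_Jy_{\fa J}$ to $x^\fa$. If $h_\fa\neq0$, the new $x^\fa$ is as in (iii).

It remains to account for these corrections. For a fixed $j$, the sums $\sum v^+_{\fa Jj}$ and $\sum v^-_{\fa Jj}$ generate $\gen{f_j}$ and have the same class in $G(f_j)$, so they are equal. By refinement, what we have subtracted is a sum of terms $te$, where $e\in M$ and $t$ is a balanced point supported on one $Z_{J_1,j,+}$ and one $Z_{J_2,j,-}$. Moreover, $6\sum_\fa y_{\fa J}\leq N_0f_J$, so what is left of $N_0w_Jf_J$ has the form $w_Je$ with $e\in M$. For each of these terms we take a functor (i) to a trivial cell of value $e$.

Let $\Psi$ be the product of all the functors chosen. It maps $\cS$ to a product of cells and valued blocks, and it resolves $\tilde\alpha$. The values of $\Psi E_k$ and $\Psi Z_k$ generate $\gen{f_J}$, because of the factor $\fa=\{J\}$, and both have class $N_1f_J$. By (M3) they are equal. Adjoin isomorphisms $\Psi Z_k\cong\Psi E_k$ whenever these objects are nonzero. This gives a stage $\cR'$ and functors $\cR\to\cS'\to\cR'$, whose composite resolves $\alpha$.

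Finally, let $X$ be a nonzero object of a cell $c$. By Lemma \ref{lemma:atoms}(a), the value of its image generates $\gen{u_c}$ and has class $q(\dim X)+\sum t_i(\dim X)e_i=p(\dim X)$. By (M3), it equals $|X|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are three ways to map a stage to another stage while preserving values. We can add a trivial cell of a given nonzero value. We can adjoin an isomorphism between two nonzero objects of equal value. By Lemma \ref{lemma:step}, we can resolve a given morphism.

Every stage is countable, and so is $M$. Hence, starting from the zero category, we can build a sequence of stages in which every such task is eventually carried out. Let $\cR_\infty$ be its direct limit.

Every element of $M$ is the value of an object of $\cR_\infty$. Only zero objects have value zero. By the construction and Lemma \ref{lemma:values}, two objects are isomorphic iff they have the same value. So the monoid of isomorphism classes of objects is $M$. Since every morphism is resolved, every $\alpha$ satisfies $\alpha\beta\alpha=\alpha$ for some $\beta$, and all idempotents split. Therefore $R=\bigoplus_{X,Y}\Hom(X,Y)$ is a countable regular algebra with local units, and $\Mon(R)\cong M$.

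Suppose that $M=\gen u$ and $|X|=u$. Then every object is a direct summand of some $X^n$. So $\cR_\infty$ is equivalent to the category of finitely generated projective modules over the unital regular algebra $\Hom(X,X)$, and we take this algebra for $R$.
\end{proof}

A ring $R$ is called {\em separative} if $\Mon(R)$ is separative \cite{AGOP}.

\begin{corollary}
A countable commutative monoid is isomorphic to $\Mon(R)$ for a separative regular ring $R$ iff it is a separative conical refinement monoid.
\end{corollary}
\begin{proof}
Combine Theorem \ref{thm:main} with \cite[Theorem 2.8]{Goo}.
\end{proof}

\begin{corollary}
For every countable separative exchange ring $E$ there is a regular ring $R$ with $\Mon(R)\cong\Mon(E)$.
\end{corollary}
\begin{proof}
By \cite[Corollary 1.3]{AGOP}, $\Mon(E)$ is a refinement monoid.
\end{proof}

\end{document}
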